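\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[plainpages,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}

\numberwithin{equation}{section}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rk}
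\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Syzygies of nodal hypersurfaces and Varchenko's bound]
{On the syzygies of nodal hypersurfaces and Varchenko's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J70, 13D02; Secondary 14J17, 14J60, 32S25}

\keywords{nodal hypersurfaces, syzygies, Arnold number, Higgs bundles, Bogomolov inequality}

\begin{abstract}
We bound the number of Jacobian syzygies of a nodal hypersurface in $\PP^n$ in the degrees following the first one in which they can occur. The bound is quadratic in the distance to that degree. It implies that Varchenko's upper bound for the number of nodes is not asymptotically sharp in any dimension $n\geq 3$, a fact which for surfaces goes back to Miyaoka. For instance, a nodal hypersurface of large degree $d$ has at most $0.441\,d^4$ nodes in $\PP^4$ and at most $0.422\,d^5$ nodes in $\PP^5$.
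\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Fix $n\geq 3$ and put $S=\C[x_0,\dots,x_n]$. Consider a hypersurface $D:f=0$ of degree $d>2$ in $\PP^n$ whose only singularities are nodes. We write $\NN$ for the set of nodes, $\mu$ for their number, and $M(f)=S/J_f$ for the quotient of $S$ by the partial derivatives of $f$. Let $ER(f)_e$ be the space of syzygies
$$\sum_{i=0}^n a_i\,\frac{\partial f}{\partial x_i}=0, \qquad a_i\in S_e,$$
modulo the Koszul ones. In the notation of \cite{D1} this is $H^n(K^*(f))_{n+e}$. These spaces measure the position of the nodes. If $\defect S_j(\NN)$ is the dimension of the cokernel of the evaluation map $S_j\to\C^{\NN}$, then
\begin{equation} \label{defect}
\defect S_j(\NN)=\dim ER(f)_{n(d-2)-1-j} \quad \text{ for } 0\leq j<n(d-2),
\end{equation}
see \cite{DSt1}, \cite{D2}. The next theorem is due to Dimca and Sticlaru \cite{DSt2} for $n$ even and to Dimca \cite{D1} for $n$ odd; see also Dimca and Saito \cite{DS}.

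\begin{thm} \label{thmA}
One has $ER(f)_e=0$ for $e<n(d-2)/2$.
\end{thm}

Let $m_j$ be the coefficient of $T^j$ in $(1+T+\dots+T^{d-2})^{n+1}$. By Theorem \ref{thmA} and the relation between syzygies and the Hilbert function of $M(f)$ in \cite{DSt1}, one has $\dim M(f)_j=m_j$ for $j\leq n(d-2)/2+d-2$. The ideal $J_f$ vanishes on $\NN$, so in this range
\begin{equation} \label{count}
\mu\leq m_j+\defect S_j(\NN).
\end{equation}
For $j=[n(d-2)/2]$ the defect is zero, and $m_j$ is the {\it Arnold number} $A_n(d)$. Thus the maximal number $\mu_n(d)$ of nodes of a nodal hypersurface of degree $d$ in $\PP^n$ satisfies
$$\mu_n(d)\leq A_n(d).$$
This is Varchenko's bound, proved in 1983 by the semicontinuity of the spectrum \cite{Va}; a Hodge theoretic proof is given in \cite{CDKP}. Its size is described by the function
$$s_n(x)=\frac{1}{n!}\sum_{0\leq i\leq x}(-1)^i\binom{n+1}{i}(x-i)^n,$$
the density of a sum of $n+1$ independent random variables uniform on $[0,1]$. Indeed $m_j=s_n(j/d)\,d^n+O(d^{n-1})$, and hence
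$$c_n:=\limsup_{d\to\infty}\frac{\mu_n(d)}{d^n}\ \leq\ \alpha_n:=s_n(n/2).$$

Varchenko's bound is attained by plane curves of every degree, and by cubics in every dimension \cite{Ka}, \cite{Go}. For surfaces, Miyaoka \cite{Mi} improved $\alpha_3=23/48$ to $4/9$, while Chmutov's examples \cite{Ch} give $c_3\geq 5/12$. For $n\geq 4$ we have found no bound in the literature with a leading coefficient smaller than $\alpha_n$. The expectation that spectral bounds are rarely sharp is recorded in \cite[Section 5]{Kl}.

Lowering $j$ by $t$ in \eqref{count} decreases $m_j$ by an amount of order $td^{n-1}$. To profit from this, one must know that the syzygies appear slowly above the degree given by Theorem \ref{thmA}. Our first result says that they do.

\begin{thm} \label{thmB}
Let $D:f=0$ be a nodal hypersurface of degree $d\geq 6$ in $\PP^n$, $n\geq 3$, with $\mu$ nodes, and put $r=(d-1)^{n-2}$. If $e=n(d-2)/2+t$ is an integer and $0\leq t\leq d/2-2$, then
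$$\dim ER(f)_e\leq \frac{\mu\, r\, t^2}{d^2r-2\mu}+3dr.$$
\end{thm}

The denominator is positive, see Lemma \ref{lemproj}. The coefficient of $t^2$ is asymptotically optimal, see Example \ref{exsharp}. Our main result is the following consequence.

\begin{thm} \label{thmC}
For every $n\geq 3$ and every $0\leq\eta<1/2$ one has
\begin{equation} \label{main}
c_n\leq s_n\left(\frac n2-\eta\right)+\frac{c_n}{1-2c_n}\,\eta^2.
\end{equation}
In particular $c_n<\alpha_n$ for every $n\geq 3$, that is, Varchenko's bound is never asymptotically sharp. The first cases beyond surfaces are as follows.
$$\begin{array}{c|ccccc}
n & 4 & 5 & 6 & 7 & 8\\ \hline
\alpha_n\approx & 0.4583 & 0.4380 & 0.4194 & 0.4026 & 0.3874\\
c_n< & 0.441 & 0.422 & 0.406 & 0.391 & 0.377
\end{array}$$
\end{thm}

\begin{cor} \label{corD}
(i) For each $n\geq 3$, the equality $\mu_n(d)=A_n(d)$ holds for only finitely many $d$.

\smallskip

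\noindent (ii) If $D\subset\PP^4$ is a nodal threefold of sufficiently large degree $d$, then its blow-up $\tilde D$ at the nodes satisfies $h^{2,1}(\tilde D)\geq 0.017\,d^4$. In particular, nodal threefolds in $\PP^4$ with $h^{2,1}(\tilde D)=0$ have bounded degree.
\end{cor}

We do not determine $c_n$. For $n=3$ our bound is weaker than Miyaoka's, and the relative improvement on $\alpha_n$ tends to $0$ as $n$ grows. Singularities other than nodes are not treated.

To prove Theorem \ref{thmB}, we project $D$ to a plane. The Jacobian algebras of the fibers form a Higgs bundle with a pole along the discriminant curve $\Delta$, as in Griffiths' description of the variation of Hodge structure \cite{Gr}. We enlarge this bundle by the syzygies, and we put a weight $\eps$ along $\Delta$ to bring its degree back to zero. Each syzygy then adds $1$ to $\ch_2$, while each node costs at most $\eps^2$. The enlarged bundle is semistable because $\Delta$ is irreducible, and the Bogomolov inequality gives the result.

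Applying the Bogomolov inequality to an extension is the method of Mumford and Reider \cite{Re}. Applying it to a Higgs bundle is how Simpson \cite{Si} proved the Miyaoka--Yau inequality, and weights along a singular curve are used in a similar spirit by Langer \cite{La}.

\section{Polar surfaces and relative Jacobian algebras} \label{sec2}

For a coherent sheaf on $\PP^2$ we regard $\deg=c_1$ and $\ch_2$ as numbers, so that $\chi=\ch_2+\frac32\deg+\rank$. A torsion free sheaf is called {\it seminegative} if all its subsheaves have degree $\leq 0$. We write $\Omega=\Omega^1_{\PP^2}$.

Choose general coordinates $z_0,z_1,z_2,w_1,\dots,w_{n-2}$ on $\PP^n$. In particular $z_0$ vanishes at no node. Put
$$r=(d-1)^{n-2},\qquad \sigma=(n-2)(d-2),\qquad f_i=\partial f/\partial z_i,$$
and consider the polar surface and the polar curve
$$\Sigma:\ \frac{\partial f}{\partial w_1}=\dots=\frac{\partial f}{\partial w_{n-2}}=0, \qquad \Gamma=\Sigma\cap D.$$
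Let $\pi:\Sigma\to\PP^2$ be the projection given by $(z_0:z_1:z_2)$, and let $\Delta=\pi(\Gamma)$. Local formulas are written in the chart $z_0=1$, the other two charts being similar. On $\Sigma$ we then have $\dd f=f_1\dd z_1+f_2\dd z_2$.

\begin{lem} \label{lemproj}
(i) The map $\pi$ is finite and flat of degree $r$.

\smallskip

\noindent (ii) At any $p\in\Gamma$ one of the following holds, in suitable analytic coordinates $u,v$ at $\pi(p)$:
\begin{enumerate}
\item[(a)] $\pi$ is \'etale and $f|_\Sigma=u$;
\item[(b)] $p\in\NN$, $\pi$ is \'etale and $f|_\Sigma=uv$;
\item[(c)] $\OO_{\Sigma,p}=\C\{u,v\}[x]/(3x^2+u)$ and $f|_\Sigma=x^3+ux+v$.
\end{enumerate}
A fiber of $\Gamma\to\Delta$ is a single point, or two points of type {\rm (a)} giving transverse branches of $\Delta$.

\smallskip

\noindent (iii) The curve $\Delta$ is irreducible of degree $dr$. It has $\kappa=\sigma dr$ cusps, the images of the points of type {\rm (c)}. Moreover $2\mu<d^2r$.
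\end{lem}

\proof
The center $z=0$ of the projection meets $D$ transversally. Hence it misses $\Sigma$, which is therefore a complete intersection, finite over $\PP^2$. This gives (i).

The points of $\Gamma$ are the singular points of the fibers of $D\dashrightarrow\PP^2$. By Mather's theorem on generic projections \cite{Ma}, see also \cite{AO}, this map is locally stable on the smooth part of $D$. As the target has dimension two, a singular fiber missing $\NN$ has one $A_1$ point, or two $A_1$ points with transverse discriminant branches, or one versally unfolded $A_2$ point. By Bertini's theorem, the fiber through a node has an $A_1$ point there and is smooth elsewhere. Now (ii) follows from the Morse lemma with parameters and the normal form of a versal unfolding of $A_2$.

The Gauss map of $D$ is generically finite. Otherwise its general fiber would be a linear space of positive dimension, on which the partial derivatives are proportional. This space would contain a node, and $D$ would be a cone over that node, contrary to $d>2$. Since $\Gamma\setminus\NN$ is the preimage of a general plane under the Gauss map, $\Gamma$ is irreducible by Bertini's theorem. It has degree $dr$, and by (ii) it is birational to $\Delta$. The Hessian of $f$ with respect to $w$ has degree $\sigma$ and cuts out on $\Gamma$ the points of type (c), each with multiplicity one. So $\kappa=\sigma dr$. Finally, intersecting $\Gamma$ with a general polar hypersurface gives $2\mu\leq d(d-1)r$.
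\endproof

Define $r_i$ by $\sum_i r_iT^i=(1+T+\dots+T^{d-2})^{n-2}$. Then $r_i=r_{\sigma-i}$, $\sum r_i=r$, and
\begin{equation} \label{variance}
\sum_i r_i\,(i-\sigma/2)^2=r\sigma d/12 .
\end{equation}
The graded ring of $\Sigma$ is free over $\C[z_0,z_1,z_2]$, with a basis of monomials in $w$ of which $r_i$ have degree $i$. For $k\in\Z$ we put
$$B_k=\pi_*\OO_\Sigma(k)=\bigoplus_i\OO(k-i)^{r_i},\qquad P_k=\bigoplus_{i<k}\OO(k-i)^{r_i},\qquad Q_k=B_k/P_k.$$
The local sections of $P_k$ are the classes of polynomials of degree $<k$ in $w$. Multiplication by $f$ is injective and sends $P_{k-d}$ to $P_k$. We set
$$L_k=P_k/fP_{k-d},\qquad H_k=\ker\bigl(\ev:L_k\to\pi_*\OO_\Gamma(k)\bigr)=(P_k\cap fB_{k-d})/fP_{k-d},$$
where $\ev$ is the restriction to $\Gamma$. Outside $\Delta$ one has $H_k=L_k$.

\begin{lem} \label{lemLH}
(i) The sheaf $L_k$ is globally generated. The sheaf $H_k$ is a seminegative vector bundle with $h^0(H_k)\leq r$.

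\smallskip

\noindent (ii) Write the analytic stalk of $B_k$ at $b\in\PP^2$ as $B'\oplus B''$, where $B'$ collects the points of $\Gamma$ over $b$ and $B''$ the other points of $\Sigma$. If $k\geq 2$, then $P_k$ projects onto $B'$. In particular $\ev$ is surjective.

\smallskip

\noindent (iii) The sheaf $L_k$ is locally free for $k<\sigma+d$.
\end{lem}

\proof
Division by $f$ identifies $H_k$ with the kernel of $f:Q_{k-d}\to Q_k$, and $Q_{k-d}$ is a sum of at most $r$ line bundles of degree $\leq 0$. This gives (i). By Lemma \ref{lemproj}, $B'$ has rank at most $2$. Its fiber at $b$ is thus spanned by polynomials of degree $\leq 1$ in $w$, and (ii) follows from Nakayama's lemma.

For (iii) we show that $f:P_{k-d}\to P_k$ is injective on the fiber at any point $b$. The scheme $\Sigma_b=\pi^{-1}(b)$ is cut out in $\C^{n-2}$ by $n-2$ equations of degree $d-1$ with no solution at infinity. The global residue defines a perfect pairing on $\OO(\Sigma_b)$, and it vanishes on polynomials of degree $<\sigma$ by the Euler--Jacobi theorem \cite[Chapter 5]{GH}. Let $g$ have degree at most $k-d-1\leq\sigma-2$, and assume $fg=0$ in $\OO(\Sigma_b)$. The linear form $g'\mapsto\mathrm{Res}(gg')$ factors through $\OO(\Sigma_b)/(f)$, which is spanned by polynomials of degree $\leq1$. So this form is zero, and $g=0$ in $\OO(\Sigma_b)$.
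\endproof

Multiplication by $\dd f$ defines maps
$$\theta:L_k\to L_{k+d}\otimes\Omega,\qquad \theta(g)=g\,(f_1\dd z_1+f_2\dd z_2).$$
They do not depend on the chart, since a change of chart adds to $\dd f$ the product of $f$ by a form on the base. We have $\theta\wedge\theta=0$, $\theta(H_k)\subset H_{k+d}\otimes\Omega$, and
\begin{equation} \label{thetaev}
\theta(g)|_\Gamma=\ev(g)\,\dd f|_\Gamma .
\end{equation}
The section $\dd f|_\Gamma$ of $\pi^*\Omega\otimes\OO_\Gamma(d)$ vanishes only at the nodes. Hence $\ker\theta\subset H_k$.

\section{A vector bundle generated by the syzygies} \label{sec3}

Let $e$ and $t$ be as in Theorem \ref{thmB}. From now on we fix
$$k=e+2-d=\sigma/2+t.$$
The hypotheses give $2\leq k<\sigma$. By Lemma \ref{lemLH}, $L_j$ is locally free for all $j\leq k+d$. Let
$$F=\ker\bigl(\theta\wedge:\ L_{k+d}\otimes\Omega\to L_{k+2d}\otimes\Omega^2_{\PP^2}\bigr).$$
The target has projective dimension at most one, so it has no subsheaf of finite length. Therefore $F$ is reflexive, hence locally free. It has rank at most $2r$ and contains $\theta(L_k)$.

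A local section $\omega$ of $F$ satisfies $\dd f\wedge\omega|_\Gamma=0$. So $\omega|_\Gamma=\res(\omega)\,\dd f$, where $\res(\omega)$ is regular outside $\NN$. At a node, write $\omega=g_1\dd u+g_2\dd v$. The condition says that $ug_1=vg_2$ modulo $uv$. Hence $v$ divides $g_1$, $u$ divides $g_2$, and $\res(\omega)$ is regular on each branch. If $\tilde\Gamma$ is the normalization of $\Gamma$, we obtain a morphism
$$\res:F\to\pi_*\OO_{\tilde\Gamma}(k),\qquad \res\circ\,\theta=\ev,\qquad \ker(\res)=F\cap(H_{k+d}\otimes\Omega).$$

Choose a complement $U$ to the Koszul syzygies in the space of all syzygies of degree $e$. Thus $\dim U=\dim ER(f)_e$.

\begin{lem} \label{lemsyz}
There is a linear map $U\to H^0(F)$, $a\mapsto\omega_a$, such that for $a\neq0$ the section $\res(\omega_a)$ takes different values on the two branches of $\Gamma$ at some node.
\end{lem}

\proof
Let $a_0,a_1,a_2$ be the coefficients of $f_0,f_1,f_2$ in $a$. As $e+2=k+d$, the formula
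$$\omega_a=a_0(z_1\dd z_2-z_2\dd z_1)+a_1(z_2\dd z_0-z_0\dd z_2)+a_2(z_0\dd z_1-z_1\dd z_0)$$
defines a global section of $L_{k+d}\otimes\Omega$. In the chart $z_0=1$ it is, up to sign, the contraction of $\dd z_1\wedge\dd z_2$ with
$$\zeta=(a_1-z_1a_0)\,\partial/\partial z_1+(a_2-z_2a_0)\,\partial/\partial z_2.$$
The syzygy and Euler's formula give $\zeta(f)=-d\cdot a_0f$ on $\Sigma$. This lies in $fP_{k+d}$, so $\omega_a\in H^0(F)$.

At a node $p$ we have $f=uv$, so $\zeta=\beta u\,\partial_u+\gamma v\,\partial_v$ with $\beta+\gamma=-d\cdot a_0$. Then $\omega_a$ is a unit times $\beta u\,\dd v-\gamma v\,\dd u$. The two values of $\res(\omega_a)$ at $p$ therefore differ by a nonzero multiple of $a_0(p)$.

Suppose that $a_0$ vanishes at all nodes. At a node, the $n$ partial derivatives other than $f_0$ are local coordinates. Subtracting local Koszul syzygies from $a$ we can thus make $a_0=0$, and what remains is a syzygy of a regular sequence. So $a$ is locally Koszul everywhere on $\PP^n$, and its class generates a submodule of finite length in the first Koszul homology module. Since $J_f$ has height $n$, that module is a shift of $\Ext^n_S(S/J_f,S)$, whose associated primes all have height $n$. Hence $a$ is Koszul, and $a=0$.
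\endproof

\begin{prop} \label{propM}
There are a vector bundle $M$ on $\PP^2$ and morphisms $\iota:L_k\to M$ and $\varphi:M\to F$, with $\varphi\iota=\theta$, such that the following hold.

\smallskip

\noindent (i) $M$ is generically generated by global sections, and $\ker\varphi$ is seminegative.

\smallskip

\noindent (ii) $\deg L_k\leq\deg M\leq dr$.

\smallskip

\noindent (iii) $\ch_2(M)-\ch_2(L_k)\geq\dim ER(f)_e-3dr$.
\end{prop}

\proof
Let $W$ be the kernel of the map $L_k\oplus(U\otimes\OO)\to F$ given by $\theta$ and $a\mapsto\omega_a$. Let $W_+\subset W$ be the step of the Harder--Narasimhan filtration which collects the slopes $>-3$. The sheaf
$$M_1=\bigl(L_k\oplus(U\otimes\OO)\bigr)/W_+$$
is an extension of a subsheaf of $F$ by $W/W_+$, so it is torsion free. Let $M$ be its double dual, and let $\iota,\varphi$ be the induced maps. Then (i) holds, and the slopes of $\ker\varphi$ are in fact $\leq-3$.

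The kernel of $\iota$ lies in $H_k$, so it has degree $\leq0$. The cokernel is generically generated by global sections, so it has degree $\geq0$. Thus $\deg M\geq\deg L_k\geq 0$. Next, $H_{k+d}\otimes\Omega\subset H_{k+d}(-1)^3$ is seminegative and $\pi_*\OO_{\tilde\Gamma}(k)$ has degree $dr$. Using $\res$, we get $\deg\varphi(M)\leq dr$. Therefore
$$0\leq \deg M\leq dr-3\rank(\ker\varphi).$$
This proves (ii), and it shows that $\rank M\leq 2r+dr/3$.

Let $(g,a)$ be a global section of $W$. Then $\res(\omega_a)=-\ev(g)$ comes from $\OO_\Gamma(k)$, so $a=0$ by Lemma \ref{lemsyz}, and $g\in H^0(H_k)$. Hence $h^0(W_+)\leq r$. Moreover $H^2(W_+)$ is dual to $\Hom(W_+,\OO(-3))=0$. It follows that $\chi(W_+)\leq r$ and
$$\chi(M)\geq\chi(M_1)\geq\chi(L_k)+\dim U-r.$$
By Riemann--Roch,
$$\ch_2(M)-\ch_2(L_k)\geq \dim U-r-\tfrac32dr-2r-\tfrac13dr\geq\dim U-3dr. \qed$$
\renewcommand{\qed}{}
\endproof

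We write $\res$ also for $\res\circ\,\varphi$, and we let $M^0\subset M$ be its kernel. This is a vector bundle, and $\varphi(M^0)\subset H_{k+d}\otimes\Omega$. Define
\begin{equation} \label{eps}
\eps=\frac{rt+\deg M-\deg L_k}{dr}.
\end{equation}

\begin{lem} \label{lemeps}
One has $0\leq\eps\leq1$.
\end{lem}

\proof
By Proposition \ref{propM} (ii), it suffices to show that $rt\leq\deg L_k$. Since $\deg B_k=rt$, the symmetry $r_i=r_{\sigma-i}$ gives
\begin{align*}
rt-\deg L_k&=\deg Q_k+\deg P_{k-d}\\
&=-\sum_{i>k}r_i\,(i-k)+\sum_{i>k'}r_i\,(i-k'),
\end{align*}
where $k'=\sigma+d-k$. As $t\leq d/2$, we have $k'\geq k$, and the right hand side is $\leq0$.
\endproof

\section{A Higgs bundle on an orbifold model of the plane} \label{sec4}

Blow up $\PP^2$ three times over each cusp of $\Delta$, so that the total transform of $\Delta$ has normal crossings. Let $Y$ be the smooth orbifold obtained by extracting a root of order $N=12dr$ of each local branch of this divisor, see \cite{MO}. Let $\rho:Y\to\PP^2$ be the projection and $C$ the reduced preimage of $\Delta$. The {\it exceptional curves} are those lying over the cusps. Outside them $\rho$ is flat, and it has the local form $(u',v')\mapsto(u'^N,v'^N)$ over a crossing of $\Delta$.

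Degrees on $Y$ are taken with respect to the pull-back $h$ of a line. The length of a sheaf at a point is divided by the order of the stabilizer. Reflexive sheaves on $Y$ are locally free, and passing from a torsion free sheaf to its double dual adds the colength to $\ch_2$. The generic fiber of a sheaf on $Y$ or on $\PP^2$ is a vector space over $K=\C(\PP^2)$, and is denoted by a subscript $K$.

\begin{lem} \label{lemexc}
Let $G$ be a vector bundle on $\PP^2$. Let $\GG$ be a vector bundle on $Y$ which is isomorphic to $\rho^*G$ outside the exceptional curves. Then $\deg\GG=\deg G$ and $\ch_2(\GG)\leq\ch_2(G)$.
\end{lem}

\proof
Filter $G$ so that the quotients $G_i$ are torsion free of rank one, and locally free near the cusps. The quotients of the induced saturated filtration of $\GG$ have the form $\rho^*G_i\otimes\OO(Z_i)\otimes I_i$. Here $Z_i$ is an exceptional divisor, and $I_i$ is an ideal of finite colength supported on the exceptional curves. The claim follows, since $h\cdot Z_i=0$ and $Z_i^2\leq0$.
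\endproof

We first put the weight $\eps$ on $B_k$. Over a cusp, in the coordinates of Lemma \ref{lemproj} (c), the ideal $(u^3,v^2)$ becomes $\OO_Y(-6Z)$ for an exceptional divisor $Z$. This ideal has multiplicity $6$, so $Z^2=-1/6$. If $y$ is a local equation of $Z$, then $u=y^2u_1$ and $v=y^3v_1$, where $u_1,v_1$ have no common zero. The strict transform of $\Delta$ is $4u_1^3+27v_1^2=0$.

Let $\A$ be the $\OO_Y$-algebra obtained from $\rho^*\pi_*\OO_\Sigma$ by enlarging, over each cusp, the factor $\OO_Y[x]$ to
$$\OO_Y[\xi],\qquad \xi=x/y,\qquad 3\xi^2+u_1=0.$$
Put $\Sigma'=\Spec\A$, with its maps $q:\Sigma'\to Y$ and $\tau:\Sigma'\to\Sigma$. Let $Z'$ be the divisor on $\Sigma'$ given by $y=0$ on these $\kappa$ factors. On them
$$f=v+\tfrac23ux=y^3f',\qquad f'=v_1+\tfrac23u_1\xi.$$
The divisor $\Gamma'=\tau^*\Gamma-3Z'$ is given there by $f'=0$, and $u_1$ does not vanish on it. So $q$ is \'etale along the whole of $\Gamma'$, and maps its branches onto branches of the strict transform of $\Delta$. From $Z'^2=-\kappa/3$ and $Z'\cdot\tau^*\Gamma=0$ we get
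\begin{equation} \label{inters}
\Gamma'\cdot h=dr,\qquad \Gamma'\cdot Z'=\kappa,\qquad \Gamma'^2=d^2r-3\kappa.
\end{equation}
Put $\lambda=3\eps+1/2$. By the choice of $N$, the divisors $\eps\Gamma'$ and $\lambda Z'$ are Cartier. We define a vector bundle on $Y$, with generic fiber $(B_k)_K$, by
$$\BB=q_*\bigl(\tau^*\OO_\Sigma(k)\otimes\OO(-\lambda Z'-\eps\Gamma')\bigr).$$

\begin{prop} \label{propB}
(i) Multiplication by $\dd f/f$, in any of the three charts, maps $\BB$ into $\BB\otimes\Omega^1_Y(\log C)$.

\smallskip

\noindent (ii) One has $\deg\BB=r(t-\eps d)$ and $\ch_2(\BB)=r(t-\eps d)^2/2$.
\end{prop}

\proof
Since $\BB$ is an $\A$-module, for (i) we need $\dd f/f\in\A\otimes\Omega^1_Y(\log C)$. This is clear outside $\tau^{-1}(\Gamma)$ and at points of type (a) or (b). Near $Z'$ we have
$$\frac{\dd f}{f}=\frac{x\,\dd u+\dd v}{f}=3\,\frac{\dd y}{y}+\frac{\xi\,\dd u_1+\dd v_1}{f'}.$$
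The last term is regular outside $\Gamma'$ and equals $\dd f'/f'$ near $\Gamma'$. This proves (i).

By \eqref{variance}, $\ch_2(B_k)=rt^2/2+\kappa/24$. Let $\BB_0=q_*(\tau^*\OO_\Sigma(k)(-\lambda Z'))$. It is obtained from $\rho^*B_k$ by replacing, over each cusp, the trivial summands generated by $1$ and $x$ by their twists by $-\lambda Z$ and $-(\lambda-1)Z$. So $\deg\BB_0=rt$ and
$$\ch_2(\BB_0)=\frac{rt^2}{2}+\frac{\kappa}{24}-\frac{\kappa}{12}\bigl(\lambda^2+(\lambda-1)^2\bigr)=\frac{rt^2}{2}-\frac32\kappa\eps^2.$$
The quotient $\BB_0/\BB$ is the direct image of the line bundle of class $kh-\lambda Z'$ on $\eps\Gamma'$. As $q$ is \'etale there, \eqref{inters} gives $\deg(\BB_0/\BB)=\eps dr$ and
$$\ch_2(\BB_0/\BB)=\eps(kdr-\lambda\kappa)-\frac{\eps^2}{2}(d^2r-3\kappa)=\eps drt-\frac{\eps^2d^2r}{2}-\frac32\kappa\eps^2.$$
In the last step we used $\kappa=\sigma dr$ and $k=\sigma/2+t$. Subtracting, we obtain (ii).
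\endproof

The space $(B_k)_K$ has a finite increasing filtration
$$\Fil_j=f^{-j}(P_{k+jd})_K,\qquad j\in\Z.$$
Multiplication by $f^j$ identifies $\Fil_j/\Fil_{j-1}$ with $(L_{k+jd})_K$. Multiplication by $\dd f/f$ maps $\Fil_j$ to $\Fil_{j+1}\otimes\Omega$, and it induces $\theta$ on the quotients. Let $\VV_j$ be the double dual of the image of $\BB\cap\Fil_j$ in $(L_{k+jd})_K$. By Proposition \ref{propB}, $\theta(\VV_j)\subset\VV_{j+1}\otimes\Omega^1_Y(\log C)$ and
\begin{equation} \label{sumV}
\sum_j\deg\VV_j=r(t-\eps d),\qquad \sum_j\ch_2(\VV_j)\geq\frac{r(t-\eps d)^2}{2}.
\end{equation}

\begin{lem} \label{lemV}
For $j>0$ one has $\rho^*H_{k+jd}\subset\VV_j$ on the whole of $Y$. Outside the exceptional curves,
$$\VV_j=\rho^*L_{k+jd}\ \text{ for } j<0,\qquad \VV_j=\rho^*H_{k+jd}\ \text{ for } j>0,$$
and $\VV_0$ consists of the sections $g$ of $\rho^*L_k$ such that $\ev(g)$ vanishes on $\eps\Gamma'$.
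\end{lem}

\proof
Let $j>0$. A local section of $H_{k+jd}$ is represented by some $g=fg_1\in P_{k+jd}$, with $g_1\in B_{k+(j-1)d}$. By Lemma \ref{lemLH} (ii), we can subtract from $g_1$ a section of $P_{k+(j-1)d}$ so that $g_1\in B''$. This does not change the class of $g$. Since $f$ is invertible on $B''$ and $\rho^*B''\subset\BB$, we get $f^{-j}g\in\BB\cap\Fil_j$. This proves the first claim.

Now work outside the exceptional curves. There $\rho$ is flat, and $f\rho^*B_{k-d}\subset\BB\subset\rho^*B_k$ because $0\leq\eps\leq1$. If $j>0$ and $g\in\BB\cap\Fil_j$, then $f^jg$ is a section of $\rho^*(P_{k+jd}\cap fB_{k+(j-1)d})$. Hence $\VV_j\subset\rho^*H_{k+jd}$. If $j\leq0$, then $f^{-j}P_{k+jd}$ is a subbundle of $B_k$ by Lemma \ref{lemLH} (iii), so it equals $B_k\cap\Fil_j$. For $j<0$ its pull-back lies in $\BB$. For $j=0$ its pull-back meets $\BB$ in the sections vanishing on $\eps\Gamma'$. The descriptions of $\VV_j$ follow.
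\endproof

We now bring in the syzygies. Let
$$\MM_1=\iota(\VV_0)+\rho^*M^0\subset M_K,$$
and let $\MM$ be the double dual of $\MM_1$.

\begin{lem} \label{lemM}
One has $\deg\MM-\deg\VV_0=\deg M-\deg L_k$ and
$$\ch_2(\MM)-\ch_2(\VV_0)\geq\ch_2(M)-\ch_2(L_k)-\eps^2\mu.$$
\end{lem}

\proof
The sheaf $\res(M)$ lies between $\pi_*\OO_\Gamma(k)=L_k/H_k$ and $\pi_*\OO_{\tilde\Gamma}(k)$. It agrees with the larger sheaf at the images of the nodes in some subset $\NN'\subset\NN$, and with the smaller one elsewhere. Therefore
\begin{equation} \label{M0}
\ch(M^0)-\ch(H_k)=\ch(M)-\ch(L_k)-|\NN'|\cdot[\mathrm{pt}].
\end{equation}
Consider the exact sequence
$$0\to\GG\to\VV_0\oplus\rho^*M^0\to\MM_1\to0.$$
The kernel $\GG$ is reflexive, and consists of the $g\in\VV_0$ with $\iota(g)\in\rho^*M^0$. Outside the exceptional curves it equals $\rho^*H_k$, by Lemma \ref{lemV} and the equality $\res\circ\,\iota=\ev$. Now Lemma \ref{lemexc} and \eqref{M0} give the claim on degrees, and also
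$$\ch_2(\MM_1)-\ch_2(\VV_0)\geq\ch_2(M)-\ch_2(L_k)-|\NN'|.$$

Work near the point of $Y$ under a node in $\NN'$, and write $\OO=\OO_Y$. The map $\res$ sends $\rho^*M$ onto $\OO/(u)\oplus\OO/(v)$. The sheaf $\MM_1$ is the preimage of the submodule generated by $(u^\eps v^\eps,u^\eps v^\eps)$. The preimage of the larger module $(u^\eps)/(u)\oplus(v^\eps)/(v)$ agrees with $\MM_1$ away from the point, so it lies in $\MM$. The quotient of these two modules is $(u^\eps,v^\eps)/(u,v)$, of length $1-\eps^2$. Hence
$$\ch_2(\MM)\geq\ch_2(\MM_1)+(1-\eps^2)|\NN'|,$$
and we conclude using $|\NN'|\leq\mu$.
\endproof

Our Higgs bundle is
$$\EE=\bigoplus_{j<0}\VV_j\ \oplus\ \MM\ \oplus\ \bigoplus_{j>0}\VV_j.$$
Its Higgs field, still denoted by $\theta$, is $(\iota\otimes1)\theta$ on $\VV_{-1}$, $\varphi$ on $\MM$, and the previous $\theta$ on the other summands. We have $\theta\wedge\theta=0$, because $\varphi\iota=\theta$ and $\varphi(M)\subset F$. The field is logarithmic along $C$. Indeed $\iota(\VV_0)\subset\MM$, while $\varphi$ maps both $\iota(\VV_0)$ and $\rho^*M^0$ into $\VV_1\otimes\Omega^1_Y(\log C)$, the latter by Lemma \ref{lemV}.

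Combining \eqref{eps}, \eqref{sumV}, Lemma \ref{lemM} and Proposition \ref{propM} (iii), we get $\deg\EE=0$ and
\begin{equation} \label{chE}
\ch_2(\EE)\geq\frac{r(t-\eps d)^2}{2}+\dim ER(f)_e-3dr-\eps^2\mu.
\end{equation}

\section{Semistability and the proof of Theorem \ref{thmB}} \label{sec5}

\begin{prop} \label{propss}
Every $\theta$-invariant subsheaf of $\EE$ has degree $\leq0$.
\end{prop}

\proof
Consider on $\PP^2$ the vector bundle
$$E=\bigoplus_{j<0}L_{k+jd}\ \oplus\ M\ \oplus\ \bigoplus_{j>0}H_{k+jd},$$
which has the same generic fiber as $\EE$. Extend $\res$ to $E$ by zero on the summands other than $M$. The field $\theta$ is regular on $\ker(\res)$, that is, it maps this kernel into $E\otimes\Omega$. By Lemma \ref{lemV}, the bundles $\EE$ and $\rho^*E$ differ only over $\Delta$. At the generic point of $\Delta$, the bundle $\EE$ is the subsheaf of $\rho^*E$ where $\res$ vanishes on $\eps\Gamma'$. In particular $\deg E=\eps dr$.

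Let $\EE'\subset\EE$ be saturated and $\theta$-invariant, and let $E'\subset E$ be the saturated subsheaf with the same generic fiber. The target of $\res$ is a torsion free sheaf of rank one on the {\it irreducible} curve $\Delta$. So either $\res(E')=0$, or $\res$ is surjective on $E'$ at the generic point of $\Delta$.

\smallskip

\noindent {\it Case 1: $\res(E')=0$.} Then $\deg\EE'=\deg E'$, and $\theta$ maps $E'$ into $E'\otimes\Omega\subset E'(-1)^3$. Comparing slopes, we see that $\theta$ vanishes on the first step of the Harder--Narasimhan filtration of $E'$. It is thus enough to show that the kernel of $\theta$ on $E$ is seminegative.

This kernel is the sum of the kernels on the summands. For $j>0$ the summand itself is seminegative. On $M$ we use Proposition \ref{propM} (i). For $j<0$, a section $g$ of the kernel satisfies $(\theta\otimes1)\theta(g)=0$ in $L_{k+(j+2)d}\otimes\Omega\otimes\Omega$. By \eqref{thetaev} this gives $\ev(g)=0$. So $g$ is a section of $H_{k+jd}$, which is seminegative.

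\smallskip

\noindent {\it Case 2: $\res(E')\neq0$.} Then $\deg\EE'=\deg E'-\eps dr=-\deg E''$, where $E''$ is the double dual of $E/E'$. At the generic point of $\Delta$ we have $E=E'+\ker(\res)$, so $\theta$ induces a regular Higgs field on $E''$. We may assume $E''\neq0$. Let $G$ be the double dual of the last Harder--Narasimhan quotient of $E''$. It suffices to show that $\deg G\geq0$.

The sheaf $E''\otimes T_{\PP^2}$ is a quotient of $E''(1)^3$, so it has no nonzero map to $G$. Hence $E_K\to G_K$ kills the image of $\theta_\zeta$, the contraction of $\theta$ with any rational vector field $\zeta$. Take $\zeta$ regular and transverse to $\Delta$ at the generic point of $\Delta$. For $j>0$, formula \eqref{thetaev} and the surjectivity of $\ev$ show that at this point
$$L_{k+jd}=H_{k+jd}+\theta_\zeta(L_{k+(j-1)d}).$$
The second term maps to zero in $G_K$; for $j=1$ this uses $\theta=\varphi\iota$. So the map $H_{k+jd}\to G$ extends to $L_{k+jd}$ in codimension one, and hence everywhere, as $G$ is reflexive. We obtain a generically surjective map
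$$M\oplus\bigoplus_{j\neq0}L_{k+jd}\to G.$$
Its source is generically generated by global sections. Therefore $\deg G\geq0$.
\endproof

We use the Bogomolov inequality in the following form, due to Simpson \cite{Si} and Mochizuki \cite[Theorem 6.5]{Mo}. On a smooth projective surface, let $G$ be a Higgs bundle with logarithmic poles along a simple normal crossing divisor, slope stable for some ample class. Then $\ch_2(G)\leq c_1(G)^2/(2\rank G)$.

\begin{cor} \label{corBog}
One has $\ch_2(\EE)\leq0$.
\end{cor}

\proof
The orbifold $Y$ has a finite cover by a scheme \cite{Vi}. Taking a Galois closure and resolving, we find a smooth projective surface $Y'$, generically finite over $Y$, such that $\C(Y')/K$ is Galois and the preimage of $C$ has simple normal crossings. The class $h$ is nef and big on $Y'$. The pull-back of $\EE$ is $h$-semistable. Indeed, the generic fiber of a maximal destabilizing Higgs subsheaf would be Galois invariant by uniqueness, and would descend to $Y$, contradicting Proposition \ref{propss}.

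Let $G$ be the double dual of a Jordan--H\"older factor of this pull-back. It is an $h$-stable logarithmic Higgs bundle with $c_1(G)\cdot h=0$. The $h$-degrees of its subsheaves are integers, and their degrees for a fixed ample class $h'$ are bounded above. So $G$ is also stable for the ample class $h+\delta h'$, when $\delta>0$ is small and rational. The Bogomolov inequality and the Hodge index theorem give $\ch_2(G)\leq c_1(G)^2/(2\rank G)\leq0$. Summing over the factors proves the claim.
\endproof

We can now prove Theorem \ref{thmB}. By \eqref{chE} and Corollary \ref{corBog},
$$\dim ER(f)_e\leq\eps^2\mu-\frac{r(t-\eps d)^2}{2}+3dr.$$
Since $2\mu<d^2r$, the right hand side is a concave quadratic function of $\eps$. It is largest at $\eps=drt/(d^2r-2\mu)$, where its value is
$$\frac{\mu rt^2}{d^2r-2\mu}+3dr. \qed$$

\section{Proof of Theorem \ref{thmC} and Corollary \ref{corD}, and an example} \label{sec6}

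One has $s_n(x)=\int_{x-1}^xs_{n-1}$. The density $s_{n-1}$ is positive on $(0,n)$, is symmetric about $n/2$, and has a strict maximum there. For $n\geq3$ this gives
\begin{equation} \label{spline}
\alpha_n<\frac12,\qquad s_n'(n/2)=s_{n-1}(n/2)-s_{n-1}(n/2-1)>0.
\end{equation}

Fix $0\leq\eta<1/2$. For large $d$, choose $t=\eta d+O(1)$ as in Theorem \ref{thmB}, and put $j=n(d-2)/2-1-t$. By \eqref{defect}, \eqref{count} and Theorem \ref{thmB}, every nodal hypersurface of degree $d$ satisfies
$$\mu\leq m_j+\frac{\mu rt^2}{d^2r-2\mu}+3dr.$$
Divide by $d^n$ and take the limit along hypersurfaces with $\mu/d^n\to c_n$. Since $c_n\leq\alpha_n<1/2$, we obtain \eqref{main}. The right hand side of \eqref{main} equals $\alpha_n-s_n'(n/2)\eta+o(\eta)$ as $\eta\to0$. By \eqref{spline}, it is smaller than $\alpha_n$ for small $\eta>0$. Thus $c_n<\alpha_n$.

For the numerical bounds, write \eqref{main} as $\psi(c_n)\leq s_n(n/2-\eta)$, where
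$$\psi(c)=c-\frac{c\,\eta^2}{1-2c}.$$
The function $\psi$ increases as long as $1-2c>\eta$. For $\eta\leq0.08$ this includes the interval $[0,11/24]$, which contains $c_4,\dots,c_8$. So $c_n<c$ whenever $c$ is in this interval and $\psi(c)>s_n(n/2-\eta)$. The following values complete the proof of Theorem \ref{thmC}.
$$\begin{array}{c|ccccc}
n & 4 & 5 & 6 & 7 & 8\\ \hline
\eta & 0.07 & 0.08 & 0.08 & 0.08 & 0.08\\
c & 0.441 & 0.422 & 0.406 & 0.391 & 0.377\\
\psi(c)> & 0.42268 & 0.40468 & 0.39217 & 0.37952 & 0.36719\\
s_n(n/2-\eta)< & 0.42228 & 0.40463 & 0.39157 & 0.37891 & 0.36692
\end{array}$$

The first claim in Corollary \ref{corD} follows, since $A_n(d)/d^n\to\alpha_n$. For the second, we use the formula
$$h^{2,1}(\tilde D)=m_{2d-5}-\mu+\defect S_{2d-5}(\NN),$$
see \cite{We}, \cite{Cy}. Here $m_{2d-5}=\frac{11}{24}d^4+O(d^3)$ and $\mu\leq0.441\,d^4$ for large $d$. It remains to note that $11/24-0.441>0.017$.

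\begin{ex} \label{exsharp}
Let $D\subset\PP^4$ be given by $\ell_1\cdots\ell_d=\ell'_1\cdots\ell'_d$, with general linear forms. Its singularities are the $\mu=\binom d2^2$ nodes $\ell_i=\ell_j=\ell'_a=\ell'_b=0$. The union of the planes $\ell_i=\ell_j=0$ is arithmetically Cohen--Macaulay, with $h$-vector $(1,2,\dots,d-1)$, and the same holds for the forms $\ell'$. The set $\NN$ is the transverse intersection of these two surfaces, so its $h$-polynomial is the product of theirs. By \eqref{defect}, for $t=\eta d+O(1)$ with $0\leq\eta<1/2$,
\begin{align*}
\dim ER(f)_{2(d-2)+t}&=\sum_{a,b\geq0,\ a+b\leq t}(d-1-a)(d-1-b)\\
&=\left(\frac{\eta^2}{2}-\frac{\eta^3}{3}+\frac{\eta^4}{24}\right)d^4+O(d^3).
\end{align*}
As $\mu=d^4/4+O(d^3)$, the bound in Theorem \ref{thmB} is $\eta^2d^4/2+O(d^3)$. Letting $\eta\to0$, we see that the term in $t^2$ in that theorem cannot be multiplied by a constant smaller than $1$.
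\end{ex}

\end{document}
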